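\documentclass[12pt,oneside]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\lead}{top}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Finitely generated $\Lambda$-free groups are CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group acting freely on a $\Lambda$-tree, for any ordered abelian group $\Lambda$, is finitely presented and CAT(0). Such a group is always $\R^k$-free for some $k$, but need not be $\Z^k$-free for any $k$.
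\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}
Let $\Lambda$ be an ordered abelian group. A group is \emph{$\Lambda$-free} if it acts by isometries on a $\Lambda$-tree so that every nontrivial element is hyperbolic. Equivalently, it carries a free Lyndon length function with values in $\Lambda$. The groups $\Z^k$ and $\R^k$ are always ordered lexicographically.
\end{defn}

The subject began with Lyndon's axioms for length functions~\cite{Lyndon} and took its geometric form in the work of Chiswell and of Morgan and Shalen; see~\cite{Chiswell}. Its central problem, which goes back to Alperin and Bass~\cite{AlperinBass}, is to describe the finitely generated $\Lambda$-free groups.

Much is known when $\Lambda$ has finitely many convex subgroups. The $\Z$-free groups are the free groups. By Rips' theorem, a finitely generated $\R$-free group is a free product of free abelian groups and surface groups~\cite{GLP}. Bass~\cite{Bass} analysed free actions on $(\Z\times\Lambda_0)$-trees. Guirardel~\cite{Guirardel} proved that finitely generated $\R^k$-free groups are finitely presented and are built by iterated cyclic splittings.

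For arbitrary $\Lambda$, Kharlampovich, Myasnikov and Serbin~\cite{KMS} proved that a \emph{finitely presented} $\Lambda$-free group is $\R^k$-free for some $k$, and conjectured that it is $\Z^k$-free. To our knowledge it has remained open whether a finitely generated $\Lambda$-free group must be finitely presented.

On the geometric side, Alibegovi\'c and Bestvina~\cite{AB} showed that limit groups are CAT(0). Bumagin and Kharlampovich~\cite{BK} extended this to finitely generated $\Z^k$-free groups, and obtained a geometrically coherent space when the length function is regular. They left the case of $\R^k$-free groups open for $k\geq2$. Our main result needs no assumption on $\Lambda$ or on the length function.

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated $\Lambda$-free group. Then $G$ is finitely presented, and its abelian subgroups are free abelian of bounded rank. Let $r$ be the largest such rank. Then $G$ is the fundamental group of a compact, geometrically coherent, locally CAT(0), piecewise Euclidean complex of dimension at most $\max\{2,r\}$, whose universal cover has isolated flats. If $r\leq1$, then $G$ is also the fundamental group of a compact locally CAT($-1$) complex of dimension at most $2$.
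\end{thm}

Geometric coherence is recalled in Definition~\ref{defn:coherent}. The dimension is the least possible unless $G$ is free, since a non-free group has cohomological dimension at least $\max\{2,r\}$. The main step is a bound on the rank of a free action.

\begin{thm}\label{thm:rank}
Let a group $G$ with $n\geq2$ generators act freely on a $\Lambda$-tree $T$. Then there is $x_0\in T$ such that the distances $d(x_0,gx_0)$, $g\in G$, generate a subgroup of $\Lambda$ of rational rank at most $3n-3$. In particular, $G$ is $\R^{3n-3}$-free.
\end{thm}

The bound on the rank is attained by the free group of rank $n$, acting on the universal cover of a trivalent graph with rationally independent edge lengths. With Guirardel's theorem, Theorem~\ref{thm:rank} gives finite presentability. Hence the results on finitely presented $\Lambda$-free groups surveyed in~\cite{KMSsurvey} apply to all finitely generated ones.

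One cannot replace $\R$ by $\Z$ in Theorem~\ref{thm:rank}. So Theorem~\ref{thm:main} covers more groups than~\cite{BK} does, even among finitely presented groups.

\begin{thm}\label{thm:example}
There is a finitely presented $\R^2$-free group which is not $\Z^k$-free for any $k$.
\end{thm}

This disproves Conjecture~1 of~\cite{KMS}. (We recall an unpublished example of this kind being attributed to Rips. We know of none in print, and claim no priority over it.)

For free groups acting on $\R$-trees the bound $3n-3$ is due to Gaboriau and Levitt~\cite{GL}, following Jiang's bound on branch points~\cite{Jiang}, and we borrow their reduction modulo $2$. The new point is to count branch points when $G$ has relations and $\Lambda$ is not Archimedean. We approximate the action by folds in the manner of Stallings. The difficulty is that two segments may become identified up to a cut of $\Lambda$ rather than up to a point. We handle this by a division argument in $\Q[\Lambda]$, in the spirit of Mora's tangent cone algorithm~\cite{Mora}.

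The fins, annuli and comparison triangles in our CAT(0) construction come from Brown's gluing theorem for negatively curved $2$-complexes~\cite{Brown}, which we adapt to allow flat tori. Cubulation and truncation~\cite{HW} offer another approach in the finitely presented case, without control of the dimension; we do not use it. Relative hyperbolicity alone should not be expected to suffice, since a hyperbolic group that is not CAT(0) has recently been announced~\cite{OpenAI}.

\medskip

Section~\ref{sec:prelim} collects the known results that we need. In Section~\ref{sec:structure} we prove Theorem~\ref{thm:rank}, and in Section~\ref{sec:gluing} we prove Theorem~\ref{thm:main}. Section~\ref{sec:example} contains the proof of Theorem~\ref{thm:example}.

\section{Length functions and actions}\label{sec:prelim}

\subsection{Free actions on $\Lambda$-trees}
We follow~\cite{Chiswell}. An action is called \emph{free} if every nontrivial element $g$ is hyperbolic. We write $A_g$ for the axis of $g$ and $\ell(g)$ for its translation length. A \emph{direction} at a point $x$ is a class of nondegenerate segments issuing from $x$, two segments being equivalent if they share a point other than $x$. A concatenation of segments without backtracking is a segment. The following facts are standard; see~\cite[Chapters 3 and 5]{Chiswell}.

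\begin{lem}\label{lem:axes}
Let $G$ act freely on a $\Lambda$-tree, and let $g,h\neq1$.
\begin{enumerate}
\item $G$ is torsion-free, commutation is transitive on $G\setminus\{1\}$, and maximal abelian subgroups are malnormal.
\item If $g$ and $h$ commute, then $A_g=A_h$. Otherwise $A_g\cap A_h$ is empty or is a segment of length less than $\ell(g)+\ell(h)$.
\item If $A_g$ and $A_h$ share at most one point and are at distance $d\geq0$, then for nonzero exponents
\[
\ell(g^{i_1}h^{j_1}\cdots g^{i_m}h^{j_m})=\ell(g)\sum|i_s|+\ell(h)\sum|j_s|+2md.
\]
\item If $A_g$ and $A_h$ share a nondegenerate segment, then one of $\ell(gh)$, $\ell(gh^{-1})$ equals $\ell(g)+\ell(h)$ and the other is smaller.
\item If $g$ moves a nondegenerate subsegment $I$ of a segment $J$ to another subsegment of $J$ by a translation of length $s>0$, then $\ell(g)=s$ and $I\cup gI\subset A_g$.
\end{enumerate}
\end{lem}

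\subsection{Basic properties of $\R^k$-free groups}

\begin{defn}\textbf{(Cyclic hierarchy)}
A group has a \emph{cyclic hierarchy} if it can be obtained from finitely generated free abelian groups by finitely many amalgamated products and HNN-extensions over trivial or infinite cyclic subgroups.
\end{defn}

\begin{thm}[Guirardel~\cite{Guirardel}]\label{thm:guirardel}
A finitely generated $\R^k$-free group is finitely presented and has a cyclic hierarchy. Its abelian subgroups are finitely generated of bounded rank, and it is hyperbolic relative to its non-cyclic maximal abelian subgroups.
\end{thm}

The hierarchy is obtained by induction on $k$ from the d\'evissage theorem of~\cite{Guirardel} and Rips' theorem, since the surface groups that occur split over $\Z$ with free vertex groups. Relative hyperbolicity uses Dahmani's combination theorem~\cite{Dahmani}.

\section{Structure of $\Lambda$-free groups}\label{sec:structure}

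\subsection{A division lemma}
Let $R=\Q[\Lambda]$, with monomials written $t^\lambda$. This is a domain; let $\mathbb F$ be its field of fractions. For $u\in R$, let $\deg u$ and $\ord u$ be the largest and smallest exponents in $u$, with $\deg0=-\infty$ and $\ord0=+\infty$. Extend $\deg$ to $\mathbb F$ by $\deg(u/v)=\deg u-\deg v$.

Fix intervals $[a_i,b_i]\subset\Lambda$ for $0\leq i\leq m$. For a vector $f=(f_0,\dots,f_m)$ put
\[
\deg f=\max_i(\deg f_i-b_i),\qquad \ord f=\min_i(\ord f_i-a_i),
\]
the first for $f\in\mathbb F^{m+1}$ and the second for $f\in R^{m+1}$. Thus $\deg f\leq0\leq\ord f$ means that the exponents of each $f_i$ lie in $[a_i,b_i]$.

\begin{lem}\label{lem:division}
Let $S$ be a submodule of $R^{m+1}$ with the following property.
\begin{itemize}
\item[$(*)$] For each $f\in S$ with $\deg f\leq0<\ord f$ there is $f'\in S$ with $f'_0=f_0$ and $\deg f'<0\leq\ord f'$.
\end{itemize}
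Then every $f\in S$ with $\deg f<\ord f$ has $f_0=0$.
\end{lem}

\begin{proof}
For $f\in R^{m+1}$ with $\deg f\leq0$, let $\lead(f)\in\Q^{m+1}$ list the coefficients of $t^{b_i}$ in $f_i$. Consider the rational vector space
\[
N=\{g\in S\mid g_0=0,\ \deg g\leq0\leq\ord g\}.
\]
Choose $g^1,\dots,g^s\in N$ whose tops form a basis of $\lead(N)$ in reduced echelon form. So there are \emph{pivot} indices $i_1,\dots,i_s$ with $\lead(g^k)_{i_l}=\delta_{kl}$. Let $W$ be the $\mathbb F$-span of the $g^k$. It suffices to show that
\[
\mathcal S=\{f\in S\setminus W\mid \deg f<\ord f\}
\]
is empty.

The matrix $(t^{-b_{i_l}}g^k_{i_l})$ differs from the identity by entries of negative degree. Hence it is invertible, and the entries of its inverse have degree at most $0$. So each $f\in\mathbb F^{m+1}$ is congruent modulo $W$ to a unique vector $\rho(f)$ with zero pivot coordinates, and
\[
\deg(f-\rho(f))\leq\max_l(\deg f_{i_l}-b_{i_l}).
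\]
In particular $\deg\rho(f)\leq\deg f$. For $f\notin W$ put $\gap f=\deg f-\deg\rho(f)$. We make two observations.
\begin{enumerate}
\item If the maximum defining $\deg f$ is not attained at a pivot index, then $\deg\rho(f)=\deg f$. This follows from the displayed inequality.
\item If $f\in\mathcal S$, then $\gap f>0$. Indeed, multiply by a monomial so that $\deg f=0$, and take $f'$ from $(*)$. Then $f-f'\in N$, so $\lead(f)\in\lead(N)$. Subtracting a rational combination of the $g^k$ therefore lowers the degree of $f$.
\end{enumerate}

Suppose that $\mathcal S\neq\emptyset$. The $a_i$, the $b_i$, the exponents of the $g^k$ and those of one element of $\mathcal S$ lie in a finitely generated subgroup $\Lambda_1$. From now on we consider only vectors with exponents in $\Lambda_1$. As $\Lambda_1$ has finitely many convex subgroups, we can choose $f\in\mathcal S$ so that the convex subgroup generated by $\eta=\gap f$ is as small as possible. Let $\Lambda'$ be the largest convex subgroup of $\Lambda_1$ not containing $\eta$. No element of $\mathcal S$ has its gap in $\Lambda'$.

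For a polynomial vector $u$ with $\deg u\leq0$, let $\ini(u)\in\Q[\Lambda']^{m+1}$ be obtained from $(t^{-b_i}u_i)_i$ by keeping only the terms with exponents in $\Lambda'$. Let $h\in\mathcal S$, and first assume $\deg h=0$. The determinant $D$ of the matrix $(\ini(g^k)_{i_l})$ lies in $\Q[\Lambda']$ and has degree $0$. By Cramer's rule there are $q_k\in\Q[\Lambda']$ of degree at most $0$ such that, for
\[
h^+=Dh-\sum_k q_kg^k,
\]
the pivot coordinates of $\ini(h^+)$ vanish. We have $\rho(h^+)=D\rho(h)$. So $h^+\notin W$, and $\deg\rho(h^+)=\deg\rho(h)=-\gap h\notin\Lambda'$.

If $\ini(h^+)$ were nonzero, (1) would give $\deg\rho(h^+)=\deg h^+\in\Lambda'$. Hence $\ini(h^+)=0$, which means that $\deg h^+$ is smaller than every element of $\Lambda'$. On the other hand, $\ord h$ and the $\ord g^k$ are nonnegative, so $\ord h^+$ is bounded below by an element of $\Lambda'$. Thus $h^+\in\mathcal S$. For general $h\in\mathcal S$ put $h^+=t^{\deg h}(t^{-\deg h}h)^+$.

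Iterating from $f$ gives a sequence $f^0=f,f^1,f^2,\dots$ in $\mathcal S$. The degrees of its terms decrease strictly modulo $\Lambda'$, and they are all at least $\deg\rho(f)=\deg f-\eta$.

Call $\lambda-b_i$ a \emph{height} of a vector $u$ if $t^\lambda$ occurs in $u_i$. Modulo $\Lambda'$, each height of $h^+$ is a height of $h$, or the sum of a height of $h$ and a height of some $g^k$. So, modulo $\Lambda'$, each $\deg f^j$ is the sum of a height of $f$ and finitely many heights of the $g^k$. The $g^k$ have finitely many heights, all nonpositive, and each one outside $\Lambda'$ has a multiple less than $-\eta$. Hence the sums that are at least $\deg f-\eta$ fall into finitely many classes modulo $\Lambda'$. This is a contradiction.
\end{proof}

\subsection{Systems of bands}
Let $K$ be a disjoint union of finitely many nondegenerate closed intervals of $\Lambda$. A \emph{germ} is a direction of $K$ at one of its points. There are two germs at an interior point and one at an endpoint.

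\begin{defn}\textbf{(System, index)}
A \emph{band} is an isometry between two closed subintervals of $K$, possibly points. It \emph{carries} the germs that point into its domain. A \emph{system} $X$ is a finite set of bands. It generates an equivalence relation on points, whose classes are the \emph{leaves}, and an equivalence relation on germs. Let $\val L$ be the number of classes of germs based at points of the leaf $L$.

We call $X$ \emph{proper} if the two germs at an interior point are never equivalent and $\val L\geq2$ for every leaf. The \emph{index} of a proper system is
\[
\ind X=\sum_L(\val L-2).
\]
\end{defn}

\begin{defn}\textbf{(Fold)}
A \emph{fold} of $X$ is a system $X\cup\{e\}$, where $e$ is a band whose domain is nondegenerate and has an endpoint $p$ lying in the same leaf of $X$ as $e(p)$.
\end{defn}

\begin{lem}\label{lem:key}\textbf{(Key Lemma)}
Let $X'=X\cup\{e\}$ be a fold of $X$. If both systems are proper and $\ind X$ is finite, then $\ind X'\leq\ind X$.
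\end{lem}

\begin{proof}
Choose coordinates so that the domain of $e$ is $[p,p']$ with $p<p'$. The band $e$ carries the right-pointing germs $y^+$ for $p\leq y<p'$ and the left-pointing germs $y^-$ for $p<y\leq p'$.

Let $\mathcal G$ be the graph whose vertices are the leaves of $X$, with an edge $y$ from the leaf of $y$ to the leaf of $e(y)$ for each $y\in[p,p']$. Let $\mathcal D$ be the graph whose vertices are the $X$-classes of germs, with an edge $y^\pm$ from the class of $y^\pm$ to the class of $e(y^\pm)$ for each germ carried by $e$. The components of $\mathcal G$ are the leaves of $X'$, and those of $\mathcal D$ are the $X'$-classes of germs. The natural map $\mathcal D\to\mathcal G$ is an immersion, since $X$ is proper. The edge $p$ is a loop. The edges $p$ and $p'$ have one lift each, and all other edges have two.

\emph{Step 1. The index grows by at most $1$.}
Let $\mathcal F$ be a maximal forest in $\mathcal G$, and let $\mathcal D_{\mathcal F}$ be its preimage in $\mathcal D$. Each component of $\mathcal D_{\mathcal F}$ embeds in $\mathcal F$. Choose a root in a component $C$ of $\mathcal F$, and count each component of $\mathcal D_{\mathcal F}$ over $C$ at its vertex nearest to the root. The root contributes its valence. Any other vertex $L$ contributes $\val L-2$, except that it contributes $\val L-1$ if the edge from $L$ towards the root is $p'$. So the number of components over $C$ is
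\[
2+\sum_{L\in C}(\val L-2)+\epsilon_C,
\]
where $\epsilon_C=1$ if $p'$ is an edge of $C$, and $\epsilon_C=0$ otherwise. The remaining edges of $\mathcal D$ can only merge components. Hence $\ind X'\leq\ind X+1$.

\emph{Step 2. The case of equality.}
Assume that $\ind X'=\ind X+1$. Then every maximal forest $\mathcal F$ contains $p'$, and $\mathcal D_{\mathcal F}$ has the same components as $\mathcal D$. This has three consequences.
\begin{enumerate}
\item[(a)] The edge $p'$ lies on no embedded circuit of $\mathcal G$.
\item[(b)] Every component of $\mathcal D$ embeds in $\mathcal G$.
\item[(c)] If $y$ is an edge of an embedded circuit $\gamma\subset\mathcal G$, then each lift of $y$ lies on a circuit of $\mathcal D$ that maps isomorphically to $\gamma$.
\end{enumerate}
For (c), choose $\mathcal F$ containing $\gamma\setminus y$. The ends of the lift are joined by a reduced path in $\mathcal D_{\mathcal F}$, whose image must be $\gamma\setminus y$. In particular, $p^+$ is a loop of $\mathcal D$.

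We claim that if $\sum c_y\,y^-$ is a rational $1$-cycle of $\mathcal D$, then $\sum c_y\,y^+$ is defined and is also a cycle. It suffices to treat an embedded circuit made of edges $y^-$. By (b) it maps isomorphically to a circuit $\gamma$, which contains neither $p$ nor, by (a), $p'$. By (c), $\gamma$ has a second lift, passing through some $y^+$. By (b) the two lifts lie in different components of $\mathcal D$. So the second lift consists entirely of edges $y^+$, which proves the claim.

\emph{Step 3. A contradiction.}
Give each interval $[\alpha,\beta]$ of $K$ two charts: the given one and its negative $[-\beta,-\alpha]$. A band with nondegenerate domain becomes two translations between charts, one for each orientation of its domain. List these translations as
\[
x\mapsto x+\tau_i,\qquad x\in[a_i,b_i],\qquad 0\leq i\leq m,
\]
the $i$th one going from the chart $\sigma(i)$ to the chart $\sigma'(i)$. Here $i=0$ corresponds to $e$ with $[a_0,b_0]=[p,p']$, and the other translation belonging to $e$ is omitted. In the free $R$-module with basis $\{v_\sigma\}$ indexed by the charts, consider the equation
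\[
\sum_i f_i\,(t^{\tau_i}v_{\sigma'(i)}-v_{\sigma(i)})=0.
\]
Let $S\subset R^{m+1}$ be its module of solutions.

Let $\Gamma$ be the graph whose vertices are the germs, with an edge from $\xi$ to $\varphi(\xi)$ whenever a band $\varphi\in X'$ carries $\xi$. Then $\mathcal D$ is obtained from $\Gamma$ by collapsing each component of the subgraph coming from $X$. So a combination of edges $y^\pm$ is a cycle of $\mathcal D$ if and only if it can be completed to a cycle of $\Gamma$ by edges coming from $X$.

Each germ points to the right in exactly one chart; name it by its base point in that chart. The edges of $\Gamma$ other than the $y^-$ then become the pairs $(i,x)$ with $a_i\leq x<b_i$. So the elements $f\in S$ with $\deg f<0\leq\ord f$ are exactly the cycles of $\Gamma$ that use no edge $y^-$, and the coefficient of $t^y$ in $f_0$ is that of $y^+$.

Now name each germ in the chart in which it points to the left. In the same way, the elements $f\in S$ with $\deg f\leq0<\ord f$ are exactly the cycles that use no edge $y^+$, and $f_0$ records the coefficients of the $y^-$.

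The claim of Step 2 therefore says that $S$ satisfies $(*)$. But the loop $p^+$ gives $f\in S$ with $\deg f<0\leq\ord f$ and $f_0=t^p$. This contradicts Lemma~\ref{lem:division}.
\end{proof}

\subsection{The rank of a free action}
Let $G$ be a non-abelian group with nontrivial generators $s_1,\dots,s_n$, acting freely on a $\Lambda$-tree $T$. We may assume that $s_1$ and $s_2$ do not commute. Let $x_0$ be an endpoint of the segment $A_{s_1}\cap A_{s_2}$, or of the bridge between these axes if they are disjoint. Then the segments $[x_0,s_j^{\pm1}x_0]$ leave $x_0$ in at least three directions.

Let $K$ be the disjoint union of the intervals $I_j=[0,\lambda_j]$, where $\lambda_j=d(x_0,s_jx_0)$. Let $\pi\colon K\to T$ map $I_j$ isometrically onto $[x_0,s_jx_0]$. A band $\varphi$ is \emph{induced} if $\pi\varphi=g\pi$ on its domain for some $g\in G$.

In a system of induced bands, equivalent germs map to the same $G$-orbit of directions of $T$. Since the action is free, distinct directions at one point lie in distinct orbits. So the two germs at an interior point are never equivalent. Call a leaf \emph{branched} if its germs map to at least three orbits of directions; then its valence is at least $3$. Call a leaf \emph{marked} if it contains an endpoint of some $I_j$ or of the domain of some band.

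Let $X_0$ consist of one-point bands joining the $2n$ endpoints of $K$ into a single leaf, the \emph{base leaf}. This leaf is branched, and $\ind X_0=2n-2$. Every system of induced bands containing $X_0$ is proper, since each leaf is the base leaf or contains an interior point.

\begin{defn}\textbf{(Good system)}
A system $X$ is \emph{good} if it is obtained from $X_0$ by finitely many folds with induced bands, and all its marked leaves are branched. We write $\Lambda_X$ for the subgroup of $\Lambda$ generated by the $\lambda_j$ and the coordinates of the endpoints of the domains and ranges of the bands.
\end{defn}

Bands preserve the set of points with coordinates in $\Lambda_X$. In particular, this set contains all marked leaves.

\begin{lem}\label{lem:mod2}
If $X$ is good, then $\Lambda_X$ is free abelian of rank at most $3n-3$.
\end{lem}

\begin{proof}
By the Key Lemma, $\ind X\leq2n-2$. So there are at most $2n-2$ marked leaves. Put
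\[
V=\Lambda_X/(2\Lambda_X+\langle\lambda_1,\dots,\lambda_n\rangle).
\]
For a point $x\in K$ with coordinate in $\Lambda_X$, let $c(x)\in V$ be the class of that coordinate.

Every band preserves $c$. This is clear for the bands of $X_0$. For a later band $e$, the points $p$ and $e(p)$ are joined by earlier bands, so $c(p)=c(e(p))$ by induction. Since $e(x)-e(p)=\pm(x-p)$, we get $c(e(x))=c(x)$.

Thus $V$ is generated by the values of $c$ on the marked leaves, and $c$ vanishes on the base leaf. Hence $\Lambda_X/2\Lambda_X$ has dimension at most $n+(2n-3)$ over $\Z/2$. Since $\Lambda_X$ is finitely generated and torsion-free, this dimension is its rank.
\end{proof}

\begin{lem}\label{lem:tighten}
If $X$ is good and $g\in G$, then $d(x_0,gx_0)\in\Lambda_{X'}$ for some good system $X'\supset X$.
\end{lem}

\begin{proof}
By a \emph{chain} we mean a sequence $J_1,\dots,J_k$ of oriented nondegenerate subintervals of $K$, together with elements $h_i\in G$, such that:
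\begin{itemize}
\item the endpoints of the $J_i$ lie in marked leaves;
\item the end of $J_i$ and the beginning of $J_{i+1}$ lie in the same leaf;
\item the segments $h_i\pi(J_i)$ concatenate to a path from $x_0$ to $gx_0$.
\end{itemize}
A word representing $g$ gives a chain.

Suppose that the path backtracks between $J_i$ and $J_{i+1}$. The two segments then intersect in a nondegenerate segment $\sigma$. Its preimages in $J_i$ and $J_{i+1}$ are matched by an induced band $e$. Adding $e$ is a fold, with $p$ the end of $J_i$.

Let $p'$ be the other endpoint of the domain of $e$. If $\sigma$ exhausts one of the two segments, then $p'$ or $e(p')$ already lies in a marked leaf. Otherwise the two segments diverge at the end of $\sigma$, and the germs at $p'$ and $e(p')$ give three orbits of directions. In either case the new leaf of $p'$ is branched, so $X\cup\{e\}$ is good.

Cut the preimages of $\sigma$ off $J_i$ and $J_{i+1}$, and discard any interval that becomes a point. This gives a chain for $X\cup\{e\}$. Either $k$ decreases, or $k$ is unchanged and there is one place of backtracking fewer. After finitely many steps we reach a good system $X'$ and a chain whose path is a segment. Then $d(x_0,gx_0)$ is the sum of the lengths of the $J_i$, which lie in $\Lambda_{X'}$.
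\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
If $G$ is abelian and nontrivial, it acts by translations on a common axis, and a point $x_0$ of that axis gives rank at most $n$. Otherwise discard any trivial generators and choose $x_0$ as above. By Lemma~\ref{lem:tighten}, any finitely many of the distances $d(x_0,gx_0)$ lie in $\Lambda_X$ for a single good system $X$. Lemma~\ref{lem:mod2} gives the bound on the rank.

An ordered abelian group of rational rank at most $k$ has at most $k$ nonzero convex subgroups, so it embeds in $\R^k$ by Hahn's theorem. Hence $g\mapsto d(x_0,gx_0)$ can be viewed as a free Lyndon length function with values in $\R^{3n-3}$.
\end{proof}

Consequently, Theorem~\ref{thm:guirardel} holds for all finitely generated $\Lambda$-free groups.

\subsection{Cyclic splittings}
We put the splittings of a cyclic hierarchy into a convenient form.

\begin{lem}\label{lem:splitting}
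Let a finitely generated $\Lambda$-free group $G$ be an amalgamated product or HNN-extension over $\Z$. After possibly replacing an HNN-extension of $H$ by an amalgam of $H$ with $\Z^2$, the splitting identifies elements $u$ and $v$ of the vertex groups such that:
\begin{enumerate}
\item $\langle v\rangle$ is maximal abelian in its vertex group;
\item in the HNN case, $u$ is not conjugate into $\langle v\rangle$ in the vertex group.
\end{enumerate}
For such a splitting, and for any splitting over the trivial group, every non-cyclic abelian subgroup of $G$ fixes a vertex of the Bass--Serre tree.
\end{lem}

\begin{proof}
Suppose that the centralizers of the edge group in both adjacent vertex groups are strictly larger than the edge group. By the normal form theorem, the centralizer of $v$ in $G$ is then non-abelian, contrary to Lemma~\ref{lem:axes}(1). So (1) holds after possibly exchanging $u$ and $v$.

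If (2) fails, change the stable letter $t$ so that the relation reads $tv^kt^{-1}=v$. By malnormality, $t$ commutes with $v$ and $k=1$. Thus $G=H*_{\langle v\rangle}\Z^2$.

By (1), (2) and Lemma~\ref{lem:axes}(1), a nontrivial element that fixes an edge fixes no other edge at the end corresponding to $v$. So it fixes no path of three edges. The same is true when the edge group is trivial. An abelian subgroup is finitely generated, so if it fixes no vertex it acts by translations on a line. This action is faithful, and the subgroup is cyclic.
\end{proof}

\section{Gluing CAT(0) spaces}\label{sec:gluing}

The two elements identified by a cyclic splitting need not have the same length in a given CAT(0) space. We therefore work with a class of spaces in which lengths can be adjusted.

\subsection{Models}

\begin{defn}\textbf{(Model)}
Consider a compact connected complex $Y$ obtained from finitely many disjoint triangulated flat tori of dimension at least $2$ by adding finitely many vertices, edges and geodesic triangles. Each added triangle has constant negative curvature, which may depend on the triangle, and its sides are attached isometrically to edges. The link of a point, with its angular metric, is a graph or a round sphere with a graph attached at finitely many points. We call $Y$ a \emph{model} if
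\begin{itemize}
\item[(L)] every embedded loop in a link that is not contained in the sphere has length at least $2\pi$.
\end{itemize}
A \emph{turn} of an edge path is the unordered pair of directions that it determines at a vertex. The \emph{angle} of the turn is their distance in the link, possibly infinite. A \emph{corner} is a turn of angle greater than $\pi$.
\end{defn}

Condition (L) is automatic away from the vertices, so it survives subdivision. To \emph{relax} a model is to replace each added triangle by one with the same side lengths and with curvature strictly closer to $0$. This strictly increases the angles of these triangles, so (L) is preserved. The same is true if we replace them by Euclidean triangles.

\begin{lem}\label{lem:link}
A model is locally CAT(0). An edge path is a local geodesic if and only if all its turns have angle at least $\pi$. Straight lines in the tori are local geodesics. Any finitely many closed geodesics become edge paths after a subdivision.
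\end{lem}

\begin{proof}
The links are locally CAT(1), and by (L) they contain no isometrically embedded circle of length less than $2\pi$. So they are CAT(1) by~\cite[II.4.16]{BH}. If all triangles were Euclidean, the first two assertions would be the usual link criterion~\cite[II.5]{BH}.

In general, subdivide the triangles more and more finely, keeping their angles bounded below, and replace the small triangles by Euclidean ones with the same sides. These complexes satisfy (L), and turns of angle at least $\pi$ remain so. Their metrics converge to the given one, with bi-Lipschitz constants tending to $1$. Hence the universal cover of $Y$ is CAT(0), and edge paths whose turns have angle at least $\pi$ lift to geodesics. Conversely, a turn of smaller angle can be shortened.

A local geodesic of length $\pi$ in a CAT(1) link is a geodesic. So straight segments in tori and in cells are local geodesics of $Y$. In particular, cells lift to convex sets. A closed geodesic therefore consists of finitely many straight segments, and we can subdivide along them.
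\end{proof}

It follows that the tori are $\pi_1$-injective. We write $|g|_Y$ for the length of a closed geodesic representing $g\in\pi_1Y$.

We use two kinds of pieces, both taken from~\cite{Brown}. A \emph{fin} is a hyperbolic triangle attached along two consecutive edges of a path, with angle $\pi-\delta$ between them.

An \emph{annulus} is obtained by gluing together the legs of a Saccheri quadrilateral of curvature $-\kappa^2$, with base of length $l$ and summit of length $l'>l$. The base becomes a closed geodesic. The summit becomes a geodesic loop with one interior angle $\pi-\delta$. The length $h$ of the legs, the distance $w$ from base to summit, and $\delta$ satisfy
\[
\cosh\kappa h=\frac{\sinh(\kappa l'/2)}{\sinh(\kappa l/2)},\qquad
\tanh\kappa w=\frac{\tanh\kappa h}{\cosh(\kappa l/2)},\qquad
\cos\frac\delta2=\frac{\cosh(\kappa l/2)}{\cosh(\kappa l'/2)}.
\]
So for fixed $l<l'$, as $\kappa\to0$ we have $\delta\to0$, while the \emph{width} $w$ tends to infinity.

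\begin{lem}\label{lem:shorten}\textbf{(Shortening)}
Let $Y$ be a model. Let $g_1,\dots,g_m\in\pi_1Y$ generate pairwise non-conjugate infinite cyclic subgroups, each its own centralizer. Let $0<l_i<|g_i|_Y$, and let $M>0$. By subdividing, relaxing, attaching fins, and finally attaching $m$ annuli of width greater than $M$ along their summits, one obtains a model in which the base $c_i$ of the $i$th annulus is a closed geodesic of length $l_i$ representing $g_i$.
\end{lem}

\begin{proof}
Subdivide so that no edge is a loop and each $g_i$ is represented by a closed geodesic edge path $\gamma_i$. Then relax. The $\gamma_i$ remain geodesic and keep their lengths. A turn of $\gamma_i$ is now a corner unless its angle is realized inside a sphere, in which case both its edges lie in a torus. Since $g_i$ has cyclic centralizer, $\gamma_i$ does not lie in a torus. So each $\gamma_i$ has a corner.

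We shall maintain the following property: each $\gamma_i$ has a corner, and if $\gamma_i$ has more than one edge, it has a corner between two distinct edges.

Suppose that some $\gamma_i$ has more than one edge, and let $e_1e_2$ be such a corner, with directions $\xi,\xi'$. Attach a fin along $e_1e_2$, and call its third side $e$. This adds an arc of length $\pi-\delta$ from $\xi$ to $\xi'$ in one link, and a dangling arc at each of the other two vertices of the fin. For small $\delta$, condition (L) still holds, because $d(\xi,\xi')>\pi$.

Consider any other turn $\{\zeta,\zeta'\}$ of one of the curves. A path from $\zeta$ to $\zeta'$ through the new arc has length at least
\[
\pi-\delta+\min\{d(\zeta,\xi)+d(\zeta',\xi'),\ d(\zeta,\xi')+d(\zeta',\xi)\}.
\]
The minimum is positive and there are finitely many turns, so this exceeds $\pi$ for small $\delta$. Hence these turns keep angle at least $\pi$, and those that were corners remain corners.

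In all the curves, replace each occurrence of $e_1e_2$ by $e$, and each occurrence of its reverse by the reverse of $e$. These occurrences do not overlap, as $e_1$ and $e_2$ are distinct edges. The angle of a turn involving $e$ is the angle of one of the turns just considered, plus the length of one or two dangling arcs. So every turn involving $e$ is a corner, and the new curves are closed geodesics. No $\gamma_i$ is a proper power, so a modified curve with more than one edge has a turn between $e$ and another edge. Thus our property is maintained.

The total number of edges in the curves has decreased. After a bounded number of steps, each $\gamma_i$ is a single edge whose only turn is a corner. These edges are distinct, by the hypothesis on the $g_i$. If each $\delta$ was small enough, $\gamma_i$ still has length greater than $l_i$.

Now attach to each $\gamma_i$ in turn an annulus with base of length $l_i$, matching the singular point of the summit with the vertex of $\gamma_i$. This adds an arc of length $\pi-\delta$ across the corner of $\gamma_i$. As before, for small $\kappa$ condition (L) holds and the other corners survive. The width exceeds $M$ for small $\kappa$, and the base is a closed geodesic.
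\end{proof}

\subsection{Cores}

\begin{defn}\label{defn:coherent}\textbf{(Geometric coherence~\cite{AB})}
A connected locally CAT(0) space is \emph{geometrically coherent} if, in every connected covering space with finitely generated fundamental group, each compact set lies in a \emph{core}. A core is a compact connected subspace that is locally CAT(0) in its path metric and whose inclusion is a $\pi_1$-isomorphism.
\end{defn}

Call a compact subset $Z$ of a cover of a model \emph{tidy} if it meets the preimage of the tori in a locally convex polyhedron, and the rest of $Z$ is a union of open cells. The links of $Z$ are obtained from those of the model by passing to a convex subset of the sphere and to a subgraph. So they satisfy (L), and $Z$ is locally CAT(0) as in Lemma~\ref{lem:link}. This remains true if the triangles are made Euclidean.

A model is \emph{tame} if the cores in Definition~\ref{defn:coherent} can be chosen tidy. The proof of the next lemma follows the argument of~\cite{AB,BK}.

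\begin{lem}\label{lem:tame}
A point, a circle and a flat torus are tame. Tameness is preserved by subdividing, by relaxing, and by attaching a fin or an annulus along its summit. A model obtained from one or two tame models by attaching an edge at both ends, or an annulus along two essential loops, is tame.
\end{lem}

\begin{proof}
A cover of a flat torus is the product of a flat torus and a Euclidean space, and we take the product of the first factor with a large cube. Subdividing and relaxing preserve tidy sets.

The preimage of an annulus in a cover consists of compact annuli and infinite strips. A given compact set meets it inside finitely many compact annuli and finitely many rectangles, at most one in each strip. We take each rectangle to be a union of consecutive lifts of the quadrilateral. If only the summit is attached, choose a tidy core of the old cover containing the old part of the compact set and the summits of these pieces. Its union with the pieces deformation retracts to it, and so is a tidy core. Fins are treated in the same way.

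In the last case the cover is a graph of spaces with trivial or cyclic edge groups. Its fundamental group is finitely generated, so it is carried by a finite connected subgraph, which we enlarge until it accounts for the given compact set. The vertex groups of this subgraph are finitely generated, because its edge groups are. For each of its edges, choose a whole edge, a whole annulus or a large rectangle. For each of its vertices, choose a tidy core of the vertex space containing the ends of these pieces and the relevant part of the compact set. The union is tidy, and it is a graph of spaces with the same graph of groups.
\end{proof}

\subsection{Proof of the main theorem}
Let $G$ be a finitely generated $\Lambda$-free group. A nontrivial element is \emph{parabolic} if its centralizer is not cyclic. A \emph{flat structure} on $G$ is a conjugation-invariant function $\nu$ on the parabolic elements that restricts to a Euclidean norm on each non-cyclic maximal abelian subgroup. Flat structures exist because these subgroups are malnormal. They restrict to flat structures on finitely generated subgroups.

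\begin{prop}\label{prop:model}
Let $\nu$ be a flat structure on $G$, let $F$ be a finite set of nontrivial non-parabolic elements, and let $M>0$. Then $G$ is the fundamental group of a tame model $Y$ such that:
\begin{enumerate}
\item each parabolic element $a$ is represented by a closed geodesic of length $\nu(a)$ in a torus;
\item $|f|_Y>M$ for all $f\in F$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction along a cyclic hierarchy. If $G$ is free abelian, take a point, a long circle or a flat torus. Otherwise $G$ has a one-edge splitting whose vertex groups satisfy the proposition. We may assume that the edge group is trivial or that the splitting is as in Lemma~\ref{lem:splitting}. By that lemma, each parabolic element of $G$ is conjugate to a parabolic element of a vertex group. So (1) will hold as long as the tori are left unchanged.

If the edge group is trivial, choose models for the vertex groups in which the elliptic elements of $F$ have length greater than $M$. Attach an edge of length greater than $M$. The other elements of $F$ must cross this edge.

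Now suppose that the splitting identifies $u$ with $v$. If $u$ is parabolic in its vertex group, put $l_1=\nu(u)$. Otherwise write $u=w^k$ with $k\geq1$ and $\langle w\rangle$ maximal abelian in the vertex group, and put $l_1=k(M+1)$.

Choose elements $g_1=v,g_2,\dots,g_m$ of the vertex groups that generate maximal abelian subgroups there, no two of these subgroups being conjugate within a vertex group. We require that each elliptic element of $F$ be conjugate in $G$ to a power of some $g_i$. If $w$ is defined, we also require $g_2=w$; this is possible by Lemma~\ref{lem:splitting}(2). Put $l_i=M+1$ for $i\geq2$.

By induction, the vertex groups have tame models satisfying (1) in which each $g_i$ is longer than $l_i$. Apply Lemma~\ref{lem:shorten} to them. Now $v$ is represented by $c_1$, of length $l_1$. The element $u$ is represented by a closed geodesic of the same length, which either lies in a torus or runs $k$ times around $c_2$. Glue $c_1$ to this geodesic by a local isometry, and call the result $Y$. Then $\pi_1Y=G$.

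In the links, the gluing adds arcs of length $\pi$ between directions at distance at least $\pi$. Adding such an arc preserves (L), and does not reduce any distance from at least $\pi$ to less than $\pi$. So $Y$ is a model, and $c_2,\dots,c_m$ are still closed geodesics. By Lemma~\ref{lem:tame}, applied last to the first annulus, $Y$ is tame.

An element of $F$ that is hyperbolic in the Bass--Serre tree must cross the first annulus, so it has length greater than $M$. An elliptic element of $F$ is conjugate to a power of some $g_i$, and has length at least $l_i$. If $i=1$, then $u$ is not parabolic. So $l_i\geq M+1$ in every case, and (2) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algebraic assertions follow from Theorems~\ref{thm:rank} and~\ref{thm:guirardel}. Take a tame model for $G$ from Proposition~\ref{prop:model}. Its tori are $\pi_1$-injective, so its dimension is at most $\max\{2,r\}$. Replacing its triangles by Euclidean ones gives a piecewise Euclidean complex that is locally CAT(0) and geometrically coherent. Since $G$ is hyperbolic relative to free abelian subgroups of rank at least $2$, the universal cover has isolated flats by~\cite[Theorem 1.2.1]{HK}.

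If $r\leq1$, there are no tori. Relax all triangles to a common negative curvature and rescale. By the link criterion, the result is locally CAT($-1$).
\end{proof}

\section{An $\R^2$-free group that is not $\Z^k$-free}\label{sec:example}

We use HNN-extensions to impose linear equations on translation lengths. The equations are chosen so that the subtractive algorithm of Arnoux and Rauzy~\cite{AR} must run forever on three related vectors. This is possible over $\R$, but parity forbids it over $\Z^k$.

\subsection{Imposing linear equations}

\begin{lem}\label{lem:encode}
Let a finitely generated free group $H$ act freely on an $\R$-tree. Let $g_1,\dots,g_m$ generate pairwise non-conjugate maximal cyclic subgroups. Suppose that their translation lengths satisfy a finite system $\Sigma$ of homogeneous linear equations over $\Z$. Then $H$ embeds in a finitely presented $\R^2$-free group $G$ such that the $\ell(g_i)$ satisfy $\Sigma$ in every free action of $G$ on a $\Lambda$-tree.
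\end{lem}

\begin{proof}
Let the free group $E$ on $r_0,\dots,r_m$ act on the universal cover of a rose with petals of lengths $1,\ell(g_1),\dots,\ell(g_m)$. The free product $H*E$ acts freely on an $\R$-tree $T_0$ containing both trees.

Discard trivial equations from $\Sigma$. Write its $N$th equation as $\sum\alpha_i\ell(g_i)=\sum\beta_i\ell(g_i)$, where $\alpha$ and $\beta$ are distinct nonzero vectors of nonnegative integers. Consider the following pairs of elements:
\begin{gather*}
(g_i,\ r_i)\quad(1\leq i\leq m),\\
(r_ir_j,\ r_ir_j^{-1}),\qquad(r_i^2r_j^2,\ r_ir_jr_ir_j^{-1})\quad(0\leq i<j\leq m),\\
(r_0^{N+2}r_1^{\alpha_1}\cdots r_m^{\alpha_m},\ r_0^{N+2}r_1^{\beta_1}\cdots r_m^{\beta_m})\quad\text{for each }N.
\end{gather*}
The members of each pair have the same translation length in $T_0$. All the elements listed generate pairwise non-conjugate maximal cyclic subgroups of $H*E$. Let $G$ be the multiple HNN-extension of $H*E$ that makes the members of each pair conjugate.

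The construction of Bass~\cite{Bass} makes $G$ act freely on a $(\Z\times\R)$-tree, where $\Z$ is the dominant factor. Take one copy of $T_0$ for each vertex of the Bass--Serre tree. An edge group has an axis in each of the two adjacent copies, and it translates these by the same amount. Parametrize them equivariantly, and join the positive end of the first to the negative end of the second, so that points with parameters $s$ and $s'$ are at distance $(1,s'-s)$. Different edges at a vertex use different axes, and these share no ray, so the result is a tree. Elements that are hyperbolic in the Bass--Serre tree are hyperbolic in it, and every other nontrivial element is hyperbolic in a copy of $T_0$. Thus $G$ is $\R^2$-free.

Now take any free action of $G$. The members of each pair have equal translation lengths, so $\ell(r_i)=\ell(g_i)$. By Lemma~\ref{lem:axes}(4), the axes of $r_i$ and $r_j$ share at most one point. If they are at distance $d$, then Lemma~\ref{lem:axes}(3) applied to the pair $(r_i^2r_j^2,r_ir_jr_ir_j^{-1})$ gives $2d=4d$. So any two of the axes meet in exactly one point. By Helly's property they all pass through one point, which they leave in distinct directions. Hence the translation length of a cyclically reduced word in the $r_i$ is the sum of the translation lengths of its letters. The last pairs now give the equations $\Sigma$.
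\end{proof}

\subsection{Balanced triples}
For elements $x,y,z$ with translation lengths $p,q,r$, put
\[
V(x,y,z)=(q+r-p,\ p+r-q,\ p+q-r).
\]
In a free action, call the triple \emph{balanced} if it freely generates a free group of rank $3$ and the three axes contain a common segment of length $L=(p+q+r)/2$.

\begin{lem}\label{lem:subtract}
The vector $V$ of a balanced triple has positive entries. Subtracting from its largest entry the sum of the other two gives the vector of another balanced triple.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:axes}(2), $L<p+q$, that is, $p+q-r>0$. The other entries are positive by symmetry.

Assume that $p\leq q,r$, so that the first entry is the largest. Invert generators so that all three translate the common segment $[0,L]$ in the positive direction. Then $x^{-1}y$ translates the nondegenerate segment $[0,L-q]$ onto $[q-p,L-p]$. It has no fixed point, so $q>p$. By Lemma~\ref{lem:axes}(5), it has translation length $q-p$ and its axis contains $[0,L-p]$. The same applies to $x^{-1}z$. So $(x,x^{-1}y,x^{-1}z)$ is balanced, with lengths $(p,q-p,r-p)$, and its vector is as claimed.
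\end{proof}

Let $\tau>1$ be the real root of $\tau^3=\tau^2+\tau+1$. The action in the next lemma is the well-known Tribonacci example; we include a proof that it is free.

\begin{lem}\label{lem:tribonacci}
The free group on $x,y,z$ acts freely on an $\R$-tree so that $(x,y,z)$ is balanced, with vector proportional to $(\tau^2,\tau,1)$.
\end{lem}

\begin{proof}
Put $(a,b,c)=(\tau^2,\tau,1)$ and $L=a+b+c$. Consider the partial translations of $[0,L]$
\[
x\colon[0,a]\to[L-a,L],\qquad y\colon[0,b]\to[L-b,L],\qquad z\colon[0,c]\to[L-c,L].
\]
By~\cite[Section I]{GL}, they extend to an action of the free group on an $\R$-tree containing $[0,L]$ with two properties. Every orbit meets $[0,L]$. A reduced word takes one point of $[0,L]$ to another only if the corresponding composition of partial translations does. The translation lengths are $b+c$, $a+c$ and $a+b$, and the three axes contain $[0,L]$. So only freeness needs proof.

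Form the graph with vertex set $[0,L]$ and with an edge labelled $g$ from $s$ to $g(s)$, for $g\in\{x,y,z\}$ and $s$ in the domain of $g$. If the action is not free, this graph contains a cyclically reduced closed path of positive length. Take a shortest one.

No edge begins in $U=(a,L]$. Since $a>b+c$, every $y$-edge and every $z$-edge ends in $U$, and an $x$-edge ends at every point of $U$. So at each vertex of the path in $U$, two of its edges end, with different labels.

Pass to the maps $y'=x^{-1}y$, $z'=x^{-1}z$ and $x$ on $[0,a]$. Their domains have lengths $(b,c,a-b-c)=(a,b,c)/\tau$. So this is a rescaled copy of the original system, with $y',z',x$ in the roles of $x,y,z$. At each vertex of the path in $U$, rewrite the two edges. Labels $\{x,y\}$ become one $y'$-edge, and labels $\{x,z\}$ become one $z'$-edge. Labels $\{y,z\}$ become a $y'$-edge and a $z'$-edge that end at the same point. The new closed path represents the same conjugacy class and is no longer than the old one.

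By minimality, only the third case occurs, and the new path is again a shortest one. Apply the same conclusion to the new path: consecutive edges labelled $y'$ and $z'$ never end at the same point. So the third case does not occur either. The original path therefore has only $x$-edges, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Define a linear map by
\[
B(a,b,c)=(2a+b+c,\ a+b,\ b+c).
\]
It multiplies $(\tau^2,\tau,1)$ by $1+\tau$. Modulo $2$ we have
\[
B(a,b,c)\equiv(b+c,\ a+b,\ b+c),\qquad B^2(a,b,c)\equiv(a+c,\ a+c,\ a+c).
\]
Hence, for each primitive $v=(a,b,c)\in\Z^3$, one of $v$, $Bv$, $B^2v$ has all entries odd. Indeed, take $B^2v$ if $a+c$ is odd, take $Bv$ if $a+c$ is even and $b+c$ is odd, and take $v$ otherwise.

For $j=1,2,3$, let $x_j,y_j,z_j$ act as in Lemma~\ref{lem:tribonacci}, with the metric scaled by $(1+\tau)^{j-1}$. Adjoin free generators $w_j$ and $w_j'$ whose axes meet this tree exactly in the two endpoints of the common segment. The free product $H$ of these three free groups of rank $5$ acts freely on an $\R$-tree. Write $V_j=V(x_j,y_j,z_j)$. For all $j$ and all $g\in\{x_j,y_j,z_j\}$ we have
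\begin{gather*}
\ell(gw_j)=\ell(g)+\ell(w_j),\qquad \ell(gw'_j)=\ell(g)+\ell(w'_j),\\
\ell(w_jw_j')=\ell(w_j)+\ell(w_j')+\ell(x_j)+\ell(y_j)+\ell(z_j),\\
V_2=BV_1,\qquad V_3=BV_2.
\end{gather*}
The elements whose lengths occur here generate pairwise non-conjugate maximal cyclic subgroups. Let $G$ be the group that Lemma~\ref{lem:encode} provides for these equations.

Suppose that $G$ acts freely on a $\Z^k$-tree. The equations hold for this action. By Lemma~\ref{lem:axes}(3) and (4), the axes of $w_j$ and $w_j'$ are disjoint, and the bridge between them has length $(\ell(x_j)+\ell(y_j)+\ell(z_j))/2$. The axes of $x_j,y_j,z_j$ meet both, so they contain the bridge. Thus all three triples are balanced.

Consider the most significant coordinate of $\Z^k$ in which some entry of $V_1$ is nonzero. In this coordinate $V_1$ equals $Nv$, where $N\geq1$ and $v\in\Z^3$ is primitive, and $V_j$ equals $NB^{j-1}v$. All more significant coordinates vanish. Choose $j$ so that $B^{j-1}v$ has odd entries, and apply Lemma~\ref{lem:subtract} repeatedly to $V_j$.

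In the chosen coordinate the three entries remain odd multiples of $N$. They also remain nonnegative, so they are positive. But their sum decreases at every step. This cannot go on forever, so $G$ is not $\Z^k$-free.
\end{proof}

\end{document}
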